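\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,bm,esint,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\mathbf p}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bh}{\mathbf h}
\newcommand{\be}{\mathbf e}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Dir}{\operatorname{Dir}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
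\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\title{The center manifold and Almgren's theorem in $C^{1,1}$ ambient spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q15, 49N60, 49Q05}

\begin{document}

\begin{abstract}
We construct a center manifold for an almost flat area minimizing current, and a Lipschitz multivalued approximation on it, when the first derivatives of the ambient metric are only log-Lipschitz. This covers $C^{1,1}$ metrics and $C^{1,1}$ submanifolds of Euclidean space. In a $C^{l,\alpha}$ submanifold, $l\ge2$, the center manifold is itself $C^{l,\alpha}$. With these objects we prove Almgren's bound on the dimension of the singular set in the same generality. The bound was known in $C^{2,\alpha}$ ambient spaces, and it can fail in a submanifold which is $C^{1,\alpha}$ for every $\alpha<1$.
\end{abstract}

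\maketitle

\section{Introduction}

The interior singular set of an $m$-dimensional area minimizing integral current has dimension at most $m-2$. This theorem of Almgren rests on the \emph{center manifold}, a surface which follows the average of the sheets so closely that the height of the current over it measures only their separation. The center manifold also dictates how smooth the ambient submanifold $\Sigma$ has to be. Almgren \cite{Alm} takes $\Sigma$ of class $C^5$. De Lellis and Spadaro \cite{DS4,DS5} take it $C^{3,\eps_0}$ and obtain a $C^{3,\kappa}$ center manifold, for a small $\kappa\le\eps_0/2$. To our knowledge the weakest hypothesis so far is that of Nardulli and Resende \cite{NR}, who treat $C^{2,\alpha}$ submanifolds and, by isometric embedding, $C^{2,\alpha}$ metrics. They expect the theorem to hold for $C^2$ metrics and leave this open.

Here we carry out the construction down to the endpoint of the H\"older scale. Set
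\[
\omega(t):=t\log(e+1/t)
\]
and call a Riemannian manifold \emph{admissible} if every point lies in a chart in which the metric $g$ is $C^1$ and $|Dg(z)-Dg(z')|\le C\omega(|z-z'|)$. Metrics of class $C^{1,1}$ are admissible, and so are $C^{1,1}$ submanifolds of Euclidean space (Lemma \ref{l:harmonic}). Our main results, Theorems \ref{t:cm} and \ref{t:approx}, provide a center manifold and an approximation on it in any admissible manifold. We then show that they do the job for which center manifolds were invented. A point is called regular if near it the current is an integer multiple of a $C^1$ submanifold.

\begin{theorem}\label{t:dim}
Let $T$ be a locally area minimizing integral current of dimension $m\ge2$ in an admissible manifold. Then the set of its interior singular points has Hausdorff dimension at most $m-2$.
\end{theorem}

To see that little room is left, consider the following variant of the branching geodesics of Hartman \cite{Har}. Near $0\in\R^m\times\R$ let
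\[
g=(1+W(y))\,dx_1^2+dx_2^2+\dots+dx_m^2+dy^2,\qquad W(y)=y^2\,\big|\log|y|\big|^3 .
\]
The function $\phi=x_1+\int_0^y\sqrt{W/(1+W)}$ has $|d\phi|_g=1$. Hence the exact form $d\phi\wedge dx_2\wedge\dots\wedge dx_m$ calibrates the graph of every solution $u(x_1)$ of $u'=\sqrt{W(u)(1+W(u))}$. Since $W^{-1/2}$ is integrable at $0$, there is a solution which vanishes exactly for $x_1\le0$. The sum of its graph and of the plane $\{y=0\}$ is area minimizing and has an $(m-1)$-dimensional singular set. Here $Dg$ has modulus of continuity $t|\log t|^3$. Moreover $g$ is the metric of the product of $\R^{m-1}$ with a surface of revolution of radius $\sqrt{1+W}$, which is $C^{1,\alpha}$ for every $\alpha<1$.

We now describe the main features of the proof and their sources. Other recent uses of center manifolds can be found in \cite{KW,KMW}.

\subsection{A Whitney-type scale}
We compare the current with minimal graphs, and stop at the first scale $r$ at which none of them is within a distance of order $r^k$, for a large $k$. The use of minimal graphs, and their correction through the linearized equation for the average, are due to Brena, De Lellis and Franceschini \cite{BDF}. The stopping rule, its Lipschitz envelope, the gluing of the graphs and the separation of the sheets at the stopping scale appear in the work of OpenAI on stationary varifolds in Euclidean space \cite[Section 7]{OA1}, \cite[Section 4]{OA2}. We follow that scheme, but use no result of those papers. Our stopping scale is not the one of \cite{DS4}, so the two sets of local estimates have the same form but cannot be compared term by term.

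\subsection{Regularity of $\cM$}
If $\Sigma$ is $C^{l,\alpha}$ with $l\ge2$, our center manifold $\cM$ is $C^{l,\alpha}$. Thus $\kappa$ is raised to $\eps_0$, and in a smooth ambient space any finite order can be reached; in Euclidean space the latter is already in \cite{OA1}. In a rough ambient space the estimate which matters is a different one: the mean curvature of $\cM$ is at most $C\omega(\bh)$, where $\bh$ bounds the height of the current over $\cM$.

\subsection{The approximating map}
The approximation theorem of \cite{DS3} needs a $C^2$ isometric embedding, which we do not have. We prove an intrinsic substitute by running Gehring's argument \cite{Geh} on the whole excess measure. Higher integrability was brought into this problem in \cite{DS3}, and Hirsch and Spolaor \cite{HiS} use a Gehring lemma for stationary two-valued graphs.

\subsection{Splitting and unique continuation}
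The inner variations in \cite{DS5} and \cite{OA1} differentiate the mean curvature of $\cM$, which we cannot do. We subtract from the first variation a suitable exact form, after which no derivative of any curvature appears. The logarithm in $\omega$ is then absorbed by a Carleman estimate of the classical type \cite{AKS}, which replaces the frequency function. The outcome is that a point of infinite order contact with minimal graphs is regular. For contact with one fixed minimal surface in Euclidean space this is a theorem of Brena and Decio \cite{BD}. Finally, a count of scales in the spirit of \cite{HoS} shows that a singular set of dimension larger than $m-2$ must contain such a point. In particular a single center manifold suffices.

\section{The construction and the main existence theorem}

This section and the next two contain the definitions and the statements. The proofs begin in Section \ref{s:flat}.

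\subsection{Notation and assumptions}
We write $z=(x,y)\in\R^m\times\R^n$, $\p(z)=x$ and $\pi_0=\R^m\times\{0\}$. Balls of $\R^m$ and $\R^{m+n}$ are denoted by $B_r(x)$ and $\bB_r(z)$, and $\bC_r(x)=B_r(x)\times\R^n$. For $B=B_r(x)$, $\|v\|_{t;B}$ is the $C^t(B_1)$ norm of $v(x+r\,\cdot)$. The mass $\|T\|$ and the orientation $\vec T$ are Euclidean, unless a metric appears as a subscript. For $Q$-valued maps we use the notation of \cite{DS1,DS2}: $\mathcal G$ is the distance, $\bm\eta\circ f$ the average and $\bG_f$ the graph. Note that $\omega$ is increasing and $\omega(Ct)\le C\omega(t)$ for $C\ge1$.

Let $g$ be a $C^1$ metric and $\rho$ the distance from a point $z$ in the constant metric $g(z)$. Then $|\nabla\rho|=1+O(\rho)$, and $\rho\nabla\rho$ has divergence $m+O(\rho)$ along every $m$-plane. Therefore the monotonicity formula holds with a factor $e^{Cr}$, together with its usual consequences \cite{Sim,Wh}. The density $\Theta$ exists and is upper semicontinuous, also along converging sequences. Blow-ups subconverge, with their masses and supports, to area minimizing cones. Outside a set of dimension $m-2$ some tangent cone is a plane, so that $\Theta$ is an integer.

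\begin{assumption}\label{a:main}
$g$ is a metric on $\R^{m+n}$ with
\begin{equation}\label{e:g}
|g-\Id|+|Dg|\le\eps,\qquad |Dg(z)-Dg(z')|\le\eps\,\omega(|z-z'|).
\end{equation}
$T$ is an integer rectifiable $m$-current without boundary in $\bC_4$, area minimizing for $g$ in $B_4\times\{|y|<1\}$. For an integer $Q\ge1$,
\[
\p_\sharp T=Q\cur{B_4},\qquad \spt T\subset\{|y|\le\eps\},\qquad \|T\|(\bC_4)\le(Q+1)|B_4| .
\]
\end{assumption}

In an admissible manifold this holds, with $\eps$ as small as we wish, along any sequence of blow-ups converging to $Q\cur{\pi_0}$: it is enough to restrict the current and cut off the metric. Note that every fibre of $\p$ over $B_4$ meets $\spt T$, and that $\|T\|(\bB_r(z))\le Cr^m$ for $z\in\bC_3$. The \emph{average} of $T$ is the function $\bar y_T\in L^1$ defined by
\[
Q\int\bar y_T\,\zeta\,dx=T\big(y\,\zeta(x)\,dx\big),\qquad dx=dx_1\wedge\dots\wedge dx_m .
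\]

\subsection{Parameters}
Constants which depend only on $m,n,Q$ are called geometric. One of them is the exponent $\gamma>0$ of Proposition \ref{p:strong}.

\begin{assumption}\label{a:par}
We fix $2\le s<\sigma$ with $\sigma\notin\mathbb N$. If $\sigma>3$ we also require $\|Dg\|_{C^{\sigma-2}}\le\eps$. We then fix
\[
k\ge\max\Big\{11,\ 1+\frac2\gamma,\ \frac{\sigma(s+1)}{\sigma-s}\Big\},
\]
and finally take $\eps$ sufficiently small, depending on $m,n,Q,s,\sigma,k$.
\end{assumption}

The constants $C$ and $c$ may depend on these six parameters, but not on $\eps$. For $\sigma<3$ nothing beyond \eqref{e:g} is asked of the metric.

\subsection{The stopping scale}
If the graph of $u$ has mean curvature vector $\vec H$, we set
\begin{equation}\label{e:H}
\bH(u):=(dy-Du\,dx)(\vec H)=a^{ij}(x,u,Du)\,\partial_{ij}u+\mathbf b(x,u,Du).
\end{equation}
Here $a^{ij}$ is the inverse of the induced metric, and $\mathbf b$ is linear in $Dg(x,u)$ with coefficients which are smooth in $g(x,u)$ and $Du$. For slopes at most $1$, $|\bH(u)|$ is comparable to $|\vec H|$, and
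\begin{equation}\label{e:coeff}
\text{replacing $u$ by $u+v$ changes $a^{ij}$ and $\mathbf b$ by at most } C\big(|Dv|+\eps\,\omega(|v|)\big).
\end{equation}

\begin{definition}[Models and chains]
A \emph{model} on a ball $B$ is a $C^2$ solution of $\bH(u)=0$ on $B$ with $|Du|\le c_0$, where $c_0$ is the geometric constant of Lemma \ref{l:pde}. It is \emph{$h$-close} if $|y-u(x)|\le h$ on $\spt T\cap\p^{-1}(B)$. Set $r_j:=16^{-j}$. A \emph{chain} at $x\in\bar B_2$ is a sequence $u_0,\dots,u_j$ in which each $u_i$ is an $A\eps r_i^k$-close model on $B_{r_i}(x)$.
\end{definition}

The geometric constant $A\ge1$ is chosen so that $u_0$ always exists, which is possible by Lemma \ref{l:pde}(b) with $\tilde u=0$ and $r=h=1$.

\begin{definition}[Whitney scale]
For $x\in\bar B_2$ let $\ell_0(x)=r_j$, where $j$ is the first index for which there is no $A\eps r_j^k$-close model on $B_{r_j}(x)$. If there is no such index, let $\ell_0(x)=0$. Set
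\[
\ell(x):=\sup_{x'\in\bar B_2}\big(\ell_0(x')-|x-x'|\big)^+,\qquad \bh:=\eps\,\ell^k .
\]
We call $\Gamma:=\{\ell=0\}$ the \emph{contact set} and, for $x\notin\Gamma$, we call $L_x:=B_{\ell(x)/2}(x)$ a \emph{Whitney ball}.
\end{definition}

The function $\ell$ is $1$-Lipschitz and $\ell_0\le\ell\le r_1$.

\subsection{The algorithm}
Before they are glued, the models have to be centered.

\begin{proposition}[Centered models]\label{p:center}
Let $K\ge k$ and let $\eps$ be small, depending also on $K$. Let $u$ be the last element of a chain at $x$, and $r$ its radius. Suppose that $u$ is $h$-close, with
\begin{equation}\label{e:range}
\eps r^K\le h\le A\eps r^k .
\end{equation}
Then there is a $Ch$-close model $u'$ on $B_{r/4}(x)$ such that
\begin{gather}
\fint_{B_{r/4}(x)}|\bar y_T-u'|\le C\eps r^2\omega(h),\label{e:center}\\
\sup_{B_{r/5}(x)}\big(|Du'|+|D^2u'|\big)+r^{-1}\|u'-u'(x)\|_{\sigma;B_{r/5}(x)}\le C\eps .\label{e:center2}
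\end{gather}
\end{proposition}

For each $j$ fix a maximal $r_j/100$-separated set $\{x_{j,i}\}_i\subset\bar B_2$ and a smooth partition of unity $\{\chi_{j,i}\}_i$ on $B_2$ subordinate to the balls $B_{r_j/50}(x_{j,i})$. Fix also a smooth $\beta_j$, with values in $[0,1]$, equal to $1$ on $\{\ell\le r_j/8\}$ and to $0$ on $\{\ell\ge r_j/4\}$. The derivatives of order $l$ of all these functions are taken to be at most $C_lr_j^{-l}$.

If $\ell_0(x_{j,i})<r_j$, there is a chain at $x_{j,i}$ ending with radius $r_j$. We let $u_{j,i}$ be its centered model, for $h=A\eps r_j^k$. Then $\psi_j:=\sum_i\chi_{j,i}u_{j,i}$ is defined on $B_2\cap\{\ell<r_j/2\}$, and we set
\begin{equation}\label{e:phi}
\varphi:=\psi_0+\sum_{j\ge1}\beta_j\,(\psi_j-\psi_{j-1})\qquad\text{on }B_{3/2}.
\end{equation}

\begin{theorem}[Existence of the center manifold]\label{t:cm}
Under Assumptions \ref{a:main} and \ref{a:par} the series \eqref{e:phi} converges in $C^s$, and
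\begin{itemize}
\item[(i)] $\|\varphi\|_{C^s(B_{3/2})}\le C\eps$;
\item[(ii)] $|y-\varphi(x)|\le C\bh(x)$ for every $(x,y)\in\spt T\cap\bC_{3/2}$;
\item[(iii)] $|\bH(\varphi)|\le C\eps\,\omega(\bh)$ on $B_{3/2}$;
\item[(iv)] $\fint_{L_x}|\bar y_T-\varphi|\le C\eps\,\ell(x)^2\omega(\bh(x))$ for every $x\in B_1\setminus\Gamma$.
\end{itemize}
\end{theorem}

The graph $\cM$ of $\varphi$ is the \emph{center manifold}.

\begin{remark}
Suppose that the ambient space is a submanifold $\Sigma$, and use the charts of Lemma \ref{l:harmonic}. If $\Sigma$ is $C^{1,1}$ or $C^2$, the choice $s=2$, $\sigma=5/2$ gives a center manifold $\cM\subset\Sigma$ of the same class. If $\Sigma$ is $C^{l,\alpha}$, the same is true with $s=l+1$, $\sigma=l+1+\alpha$.
\end{remark}

\section{The approximation on $\cM$ and its estimates}

We use the vertical fibres of the chart as a transversal bundle for $\cM$. Let $T_\varphi$ be the image of $T$ under $(x,y)\mapsto(x,y-\varphi(x))$, and set $E:=(\bh/\ell)^2=\eps^2\ell^{2k-2}$.

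\begin{theorem}[Local estimates]\label{t:approx}
Under the hypotheses of Theorem \ref{t:cm} there is a Lipschitz map $N:B_{5/4}\to\mathcal A_Q(\R^n)$ with the following properties. Over $\Gamma$ we have $N=Q\cur0$ and $T_\varphi=\bG_N$. For $x\in B_1\setminus\Gamma$, with $\ell,\bh,E$ evaluated at $x$,
\begin{gather}
\Lip(N|_{L_x})\le CE^\gamma,\qquad \sup_{L_x}|N|\le C\bh,\qquad \int_{L_x}|DN|^2\le CE\ell^m,\label{e:N1}\\
\|T_\varphi-\bG_N\|(\p^{-1}(L_x))\le CE^{1+\gamma}\ell^m,\qquad \fint_{L_x}|\bm\eta\circ N|\le C\eps\,\ell^2\omega(\bh).\label{e:N2}
\end{gather}
\end{theorem}

\section{Further conclusions: splitting and unique continuation}

Where the algorithm stops, the sheets are separated: no single valued map is much closer to the current than $\varphi$ is.

\begin{proposition}[Splitting]\label{p:split}
Under the hypotheses of Theorem \ref{t:cm}, the following hold for every Borel map $v:B_4\to\R^n$.
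\begin{itemize}
\item[(i)] If $\ell_0(x')>0$ and $B\subset B_{2\ell_0(x')}(x')$ is a ball of radius $\ell_0(x')/2$, then
\[
\int_{\p^{-1}(B)}|y-v(x)|^2\,d\|T\|\ge c\,\eps^2\ell_0(x')^{m+2k}.
\]
\item[(ii)] If $\ell_0(x)\le|x|/2$ on $\bar B_2$, then $\ell(x)\le|x|/2$ and
\begin{equation}\label{e:split}
\int_{B_r}\bh^2\le C\int_{\bC_r}|y-v(x)|^2\,d\|T\|\qquad\text{for all }r\le1 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{theorem}[Unique continuation]\label{t:uc}
Let $T$ be area minimizing and without boundary near $0$, for a metric with $g(0)=\Id$ and log-Lipschitz first derivatives. Let $Q\cur{\pi_0}$ be its only tangent cone at $0$. Assume that for every $K$ and every sufficiently small $r$ there is a model $u$ on $B_r$ with $|y-u(x)|\le r^K$ on $\spt T\cap\bB_r$. Then $0$ is a regular point.
\end{theorem}

\section{Currents close to a plane}\label{s:flat}

\subsection{Flattening}
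Let $u\in C^2(B_{8r}(x_0))$ satisfy $|Du|+|D^2u|\le C\eps$, with $r\le1/16$. To \emph{flatten along $u$ at scale $r$} is to apply the map $(x,y)\mapsto r^{-1}(x-x_0,y-u(x))$. It carries $r^{-2}g$ to a $C^1$ metric $G$, and $T$ to a current $S$ which is area minimizing for $G$. From now on $\vec H$ denotes the mean curvature vector, for $G$, of the slices $\{y=\text{const}\}$. By \eqref{e:g} and \eqref{e:coeff}, $|G-\Id|\le C\eps$, $|DG|\le C\eps r$ and
\begin{equation}\label{e:G}
|DG(x,y)-DG(x,0)|\le C\eps r\,\omega(r|y|),\qquad |\vec H|\le Cr|\bH(u)|+C\eps r\,\omega(r|y|).
\end{equation}
This leads to the following setting.

\begin{assumption}\label{a:flat}
$S$ is integer rectifiable and without boundary in $\bC_8$, its mass is bounded by a geometric constant, and $\p_\sharp S=Q\cur{B_8}$. It is area minimizing for $G$ in $B_8\times\{|y|<1\}$. For some $0<\bar h\le\bar\eps$,
\[
|G-\Id|+|DG|\le\bar\eps,\qquad \spt S\subset\{|y|\le\bar h\},\qquad |\vec H|\le\bar\eps\,\bar h\ \text{ on }\{|y|\le\bar h\}.
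\]
\end{assumption}

In the rest of this section all constants are geometric and $\bar\eps$ is small. We set
\[
\theta:=|\vec S-\vec\pi_0|,\qquad \be_S(U):=\|S\|(\p^{-1}(U))-Q|U|=\tfrac12\int_{\p^{-1}(U)}\theta^2\,d\|S\| .
\]
Where $\theta\le1/2$ the tangent plane is the graph of a linear map $p:\R^m\to\R^n$, and $|p|$ is comparable to $\theta$. Elsewhere we set $p=0$.

For an $m$-plane $P$ let $F(z,P):=\tr_P\nabla^2y\in\R^n$. On a $C^2$ submanifold, $\Delta y-F$ is the image of the mean curvature vector under $dy$. In particular $F(z,\pi_0)=-dy(\vec H)$. Since $|\nabla^Sy|$ is comparable to the distance of the unoriented tangent plane from $\pi_0$, along $S$ we have
\begin{equation}\label{e:F}
|F|\le C\big(|\vec H|+|DG|\,|\nabla^Sy|\big).
\end{equation}
The first variation along the fields $\zeta\nabla y^\alpha$ gives
\begin{equation}\label{e:lap}
\int\big(G(\nabla^S\zeta,\nabla^Sy)+\zeta F\big)\,d\|S\|_G=0\qquad\text{for all }\zeta\in C^1_c .
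\end{equation}

We also use the $m$-form $\Omega(\xi):=G(\xi,\vec\pi_0)/|\vec\pi_0|_G$. It has unit length and is dual to the tangent planes of the slices. Expressing $d\Omega$ through $\nabla\Omega$, we find for every vector $Y$
\begin{equation}\label{e:dOmega}
d\Omega(Y\wedge\vec\pi_0)=-|\vec\pi_0|_G\,G(\vec H,Y).
\end{equation}

\subsection{Multiple valued maps}
We need the following facts. None of them involves an ambient manifold.
\begin{itemize}
\item[(Q1)] There are a biLipschitz embedding $\bm\xi$ of $\mathcal A_Q(\R^n)$ in a Euclidean space and a Lipschitz retraction $\bm\rho$ onto its image \cite[Theorem 2.1]{DS1}. To \emph{interpolate} maps $f_i$ with a partition of unity $\chi_i$ is to form $\bm\xi^{-1}\circ\bm\rho\,(\sum\chi_i\,\bm\xi\circ f_i)$.
\item[(Q2)] Bounded sequences in $W^{1,2}$ are precompact in $L^2$, and $\Dir$ is lower semicontinuous \cite{DS1}. On a ball, each $w\in W^{1,2}$ is an $L^2$ limit of Lipschitz maps $w_i$ with $|Dw_i|\to|Dw|$ in $L^2$ \cite[Section 3]{DS3}.
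\item[(Q3)] A Dir-minimizing map $w$ on a ball is continuous. Either $w=Q\cur{\bm\eta\circ w}$ everywhere, or this equality holds only on a set of dimension at most $m-2$ \cite[Theorem 0.9, Proposition 3.22]{DS1}.
\item[(Q4)] If $\Lip(f)\le1$, then $\be_{\bG_f}(U)=(\frac12+O(\Lip(f)^2))\Dir(f,U)$ \cite[Corollary 3.3]{DS2}.
\item[(Q5)] Let $S$ be any integer rectifiable current without boundary in $\bC_{4r}(x)$, with $\p_\sharp S=Q\cur{B_{4r}(x)}$. Let $Cr^{-m}\be_S(B_{4r}(x))<\lambda<1$, and let $\mathcal K\subset B_{3r}(x)$ be the set where the maximal function of $\be_S\llcorner B_{4r}(x)$ is less than $\lambda$. Then there is a $Q$-valued $f$ on $B_{3r}(x)$ with $\Lip(f)\le C\lambda^{1/2}$ and $\bG_f=S$ over $\mathcal K$ \cite[Proposition 2.2]{DS3}.
\end{itemize}
Under Assumption \ref{a:flat} we can project the values of $f$ in (Q5) onto $\{|y|\le\bar h\}$. Note also that
\begin{equation}\label{e:bad}
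\|S-\bG_f\|(\bC_{3r}(x))\le C|B_{3r}(x)\setminus\mathcal K|+\be_S(B_{3r}(x)\setminus\mathcal K).
\end{equation}

\subsection{Comparison estimates}

\begin{lemma}\label{l:comp}
Let Assumption \ref{a:flat} hold. If $B\subset B_8$ is a closed ball and $S'-S$ is an integral cycle with compact support in $\p^{-1}(B)$, then
\begin{equation}\label{e:comp}
\be_S(B)\le(1+C\bar\eps)\,\be_{S'}(B)+C\bar\eps\,\bar h^2|B| .
\end{equation}
Moreover $\be_S(B_7)\le C\bar h^2$.
\end{lemma}

\begin{proof}
Projecting onto a convex set, we may assume $\spt S'\subset\{|y|\le\bar h\}$. By the constancy theorem $\p_\sharp(S-S')=0$. Apply the homotopy formula to $(x,y)\mapsto(x,ty)$ and use \eqref{e:dOmega}:
\[
|(S-S')(\Omega)|\le C\sum_{R=S,S'}\int_{\p^{-1}(B)}\bar h\,\bar\eps\,\big(\bar h+|\vec R-\vec\pi_0|\big)\,d\|R\|\le C\bar\eps\big(\bar h^2|B|+\be_S(B)+\be_{S'}(B)\big).
\]
For a unit $m$-vector $\xi$ we have $|\xi|_G-\Omega(\xi)=(\frac12+O(\bar\eps))|\xi-\vec\pi_0|^2$. Thus the minimality of $S$ gives \eqref{e:comp}.

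Let now $7\le t<t'<8$. Take for $S'$ the image of $S$ under $(x,y)\mapsto(x,\chi(x)y)$, where $0\le\chi\le1$ vanishes near $\bar B_t$ and equals $1$ outside $B_{t'}$. Then $\be_{S'}(\bar B_t)=0$. The Jacobian of this map on $S$ exceeds $\langle dx,\vec S\rangle$ by at most $C(\theta^2+\bar h^2|D\chi|^2)$, as one checks separately for $\theta\le1/2$ and $\theta>1/2$. Hence
\[
\be_S(\bar B_t)\le C\,\be_S(\bar B_{t'}\setminus\bar B_t)+C\bar h^2(t'-t)^{-2}.
\]
Filling the hole and iterating, we obtain the last claim.
\end{proof}

We shall use \eqref{e:comp} in the following form. Let $f$ be a Lipschitz $Q$-valued map and $Z_t:=\partial\big((S-\bG_f)\llcorner\bC_t(x)\big)$, so that $\int\mathbf M(Z_t)\,dt$ is at most the mass of $S-\bG_f$. Let $f'$ agree with $f$ near $\partial B_t(x)$, with $\Lip(f')\le1$. Replace $S$ in $\bC_t(x)$ by $\bG_{f'}$ plus an isoperimetric filling of $Z_t$. For a.e.\ $t$ we get, by (Q4),
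\begin{equation}\label{e:replace}
\be_S(\bar B_t(x))\le\big(\tfrac12+C\bar\eps+C\Lip(f')^2\big)\Dir(f',B_t(x))+C\,\mathbf M(Z_t)^{\frac m{m-1}}+C\bar\eps\,\bar h^2t^m .
\end{equation}

\subsection{Approximation with superlinear error}

\begin{proposition}\label{p:strong}
There is a geometric $\gamma\in(0,\frac12)$ with the following property. Under Assumption \ref{a:flat} there are $f:B_4\to\mathcal A_Q(\R^n)$ and $\mathcal K\subset B_4$ such that $\bG_f=S$ over $\mathcal K$ and
\begin{gather*}
|f|\le C\bar h,\qquad \Lip(f)\le C\bar h^{2\gamma},\qquad \Dir(f,B_4)\le C\bar h^2,\\
|B_4\setminus\mathcal K|+\|S-\bG_f\|(\bC_4)\le C\bar h^{2+2\gamma}.
\end{gather*}
\end{proposition}

\begin{proof}
Write $\be=\be_S$. Let $\mathbf d$ be its upper density with respect to Lebesgue measure, and $D_\lambda:=\{\mathbf d>\lambda\}$. The singular part of $\be$ is carried by every $D_\lambda$.

\emph{Step 1.} We claim that there are $\Lambda>1$ and $\lambda_0>0$ as follows. Suppose that $\Lambda\bar h^2\le\lambda\le\lambda_0$, $\bar B_{15r}(x)\subset B_7$, $\be(\bar B_r(x))\ge\lambda|B_r|$ and $\be(\bar B_{15r}(x))\le\lambda|B_{15r}|$. Then
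\begin{equation}\label{e:level}
\lambda r^m\le C\,\be\big(B_{3r}(x)\cap D_{\lambda/\Lambda}\setminus D_{\Lambda\lambda}\big).
\end{equation}

We drop the center $x$. Apply (Q5) at the level $\lambda^{1/(2m)}$. By the maximal inequality and \eqref{e:bad}, both $|B_{3r}\setminus\mathcal K|$ and the mass of $S-\bG_f$ are at most $C\lambda^{1-1/(2m)}r^m$. Moreover $|Df|^2\le C\mathbf d$ a.e.\ on $\mathcal K$, so that $\Dir(f,B_{3r})\le C\lambda r^m$. Given $\eta\in(0,1)$, we can thus choose $t\in(2r,3r)$ with
\[
\Dir(f,B_t\setminus B_{t-\eta r})\le C\eta\lambda r^m,\qquad \mathbf M(Z_t)\le C\lambda^{1-\frac1{2m}}r^{m-1}.
\]
Let $\xi_0$ be the mean of $\bm\xi\circ f$ on $B_{3r}$, and $\chi\in C_c^\infty(B_t)$ a cutoff equal to $1$ on $B_{t-\eta r}$. Set $f'=\bm\xi^{-1}\circ\bm\rho\,(\chi\xi_0+(1-\chi)\,\bm\xi\circ f)$. Then $\Lip(f')\le1$ if $\lambda_0$ is small in terms of $\eta$. Let $q=\frac{2m}{m+2}\in[1,2)$. By \eqref{e:replace} and the Sobolev--Poincar\'e inequality,
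\[
\lambda\le C\eta\lambda+C\eta^{-2}\Big(\fint_{B_{3r}}|Df|^q\Big)^{2/q}+C\lambda^{\frac{2m-1}{2m-2}}+C\bar h^2 .
\]
Fix $\eta$ small. For $\lambda_0$ small and $\Lambda$ large we get $\fint_{B_{3r}}|Df|^q\ge c\lambda^{q/2}$, with $c$ independent of $\lambda_0$ and $\Lambda$. The sets $B_{3r}\setminus\mathcal K$, $\mathcal K\setminus D_{\lambda/\Lambda}$ and $\mathcal K\cap D_{\Lambda\lambda}$ contribute to this mean at most $C\lambda^{q/2}$ times
\[
\lambda^{(1-\frac q2)(1-\frac1{2m})},\qquad \Lambda^{-q/2},\qquad \Lambda^{q/2-1},
\]
respectively. So, for suitable $\lambda_0$ and $\Lambda$, half of it comes from $\mathcal K\cap D_{\lambda/\Lambda}\setminus D_{\Lambda\lambda}$. There $|Df|^q\le C(\lambda/\Lambda)^{q/2-1}\mathbf d$, and \eqref{e:level} follows.

\emph{Step 2.} By Lemma \ref{l:comp}, a ball $B\subset B_7$ with $\be(B)\ge\lambda|B|$ has radius at most $\rho_\lambda:=C(\bar h^2/\lambda)^{1/m}$. Let $t+15\rho_\lambda\le7$. For $x\in D_\lambda\cap B_t$ take the largest $r\le\rho_\lambda$ with $\be(\bar B_r(x))\ge\lambda|B_r|$; then Step 1 applies. By Vitali's lemma we select disjoint balls $B_{3r}(x)$ such that the balls $B_{15r}(x)$ cover $D_\lambda\cap B_t$. Summing \eqref{e:level},
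\[
\be(D_{\Lambda\lambda}\cap B_t)\le\be(D_\lambda\cap B_t)\le C\,\be\big(B_{t+15\rho_\lambda}\cap D_{\lambda/\Lambda}\setminus D_{\Lambda\lambda}\big).
\]
Hence $\be(D_{\Lambda\lambda}\cap B_t)\le\frac C{C+1}\,\be(D_{\lambda/\Lambda}\cap B_{t+15\rho_\lambda})$. We iterate along $\lambda,\Lambda^{-2}\lambda,\dots$, and stop at a multiple of $\bar h^2$ so large that the numbers $15\rho_\lambda$ add up to less than $1$. For some $\gamma_1\in(0,1)$ we obtain
\[
\be(D_\lambda\cap B_6)\le C\bar h^2(\bar h^2/\lambda)^{\gamma_1}\qquad\text{for }0<\lambda\le\lambda_0 .
\]

\emph{Step 3.} Apply (Q5) in $\bC_6$ with $\lambda=\bar h^{\gamma_1/2}$. We have
\[
|B_4\setminus\mathcal K|\le C\lambda^{-1}\be(D_{\lambda/2}\cap B_6)\le C\bar h^{2+\gamma_1},\qquad \be(B_4\setminus\mathcal K)\le\lambda|B_4\setminus\mathcal K|+\be(D_\lambda\cap B_6).
\]
All the claims follow with $\gamma=\gamma_1/8$.
\end{proof}

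\begin{lemma}\label{l:blow}
Let $S_j$ satisfy Assumption \ref{a:flat} with $\bar\eps_j\to0$, and let $f_j$ be given by Proposition \ref{p:strong}. Then a subsequence of $f_j/\bar h_j$ converges in $L^2(B_4)$ to a map $w$ which is Dir-minimizing in $B_3$.
\end{lemma}

\begin{proof}
The limit exists by (Q2). Let $w'\in W^{1,2}$ agree with $w$ outside $B_3$, and fix $\eta\in(0,1)$. By the pigeonhole principle there are $3<t_1<t_2<4$ such that $w$, and $f_j/\bar h_j$ along a subsequence, have energy at most $\eta$ in $B_{t_2}\setminus B_{t_1}$. Choose a Lipschitz $w''$ with
\[
\int\mathcal G(w'',w')^2\le\eta(t_2-t_1)^2,\qquad \int(|Dw''|-|Dw'|)^2\le\eta^2 .
\]
In the inner half of the annulus interpolate between $\bar h_jw''$, inside, and $f_j$, outside. The resulting maps $f_j'$ have $\Lip(f_j')\to0$ and, for large $j$, energy at most $C\eta\bar h_j^2$ in the annulus. Choose $t$ in the outer half with $\mathbf M(Z_t)=O(\bar h_j^2)$. By (Q4) and Proposition \ref{p:strong},
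\[
\be_{S_j}(B_{t_1})\ge\tfrac12\Dir(f_j,B_{t_1})-o(\bar h_j^2).
\]
Dividing \eqref{e:replace} by $\bar h_j^2$ and passing to the limit, we find $\Dir(w,B_3)\le\Dir(w',B_3)+C\eta$.
\end{proof}

\section{Construction of the center manifold and of the approximation}

\subsection{Estimates along a chain}

\begin{lemma}\label{l:chain}
If $u_0,\dots,u_j$ is a chain at $x$ and $B=B_{r_j/2}(x)$, then
\[
\sup_B\big(|Du_j|+|D^2u_j|\big)+r_j^{-1}\|u_j-u_j(x)\|_{t;B}\le C\eps\qquad\text{for }t=\tfrac52\text{ and }t=\sigma .
\]
\end{lemma}

\begin{proof}
Let $B^i=B_{r_i/2}(x)$ and $\Lambda=\eps+\max_i\sup_{B^i}|Du_i|$. Every fibre meets $\spt T$, so $|u_0|\le C\eps$ and $|u_i-u_{i-1}|\le C\eps r_i^{11}$ on $B_{r_i}(x)$. Thus $u_i$ has oscillation at most $C\Lambda r_i$, and Lemma \ref{l:pde}(a) gives $\|u_i-u_i(x)\|_{t;B^i}\le C\Lambda r_i$. Interpolating between $C^0$ and $C^{5/2}$,
\[
\|u_i-u_{i-1}\|_{2;B^i}\le C(\eps r_i^{11})^{1/5}(\Lambda r_i)^{4/5}=C\eps^{1/5}\Lambda^{4/5}r_i^3 .
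\]
Summing, $|Du_i|+|D^2u_i|\le C\eps^{1/5}\Lambda^{4/5}$ on $B^i$ for every $i$. This forces $\Lambda\le C\eps$.
\end{proof}

\subsection{Proof of Proposition \ref{p:center}}\label{ss:center}
Flatten along $u$ at scale $r/16$, and set $\bar h=16h/r$ and $\delta=\eps r\,\omega(h)$. By \eqref{e:range},
\[
\bar h^2\le C\delta,\qquad \delta\le C(K)\,\eps|\log\eps|\,\bar h .
\]
So, by \eqref{e:G}, Assumption \ref{a:flat} holds with $\bar\eps=C(K)\eps|\log\eps|$.

\emph{The equation for the average.} Let $a_{ij}(x)=G_{ij}(x,0)$ and $J=\sqrt{\det a}$. The slice $\{y=0\}$ is minimal, so $F(x,0,\pi_0)=0$. Let the matrices $F^j(x)$ be the derivatives of $F$ with respect to the slope $p_j$ at $(x,0,\pi_0)$. Along $S$, for $\zeta=\zeta(x)$,
\begin{gather*}
G(\nabla^S\zeta,\nabla^Sy)=a^{ij}\partial_i\zeta\,p_j+O\big(|D\zeta|(\theta^2+\bar h^2)\big),\qquad F=F^jp_j+O(\theta^2+\delta),\\
\|S\|_G=\big(J\langle dx,\vec S\rangle+O(\theta+\bar h)\big)\|S\| .
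\end{gather*}
Since $\partial S=0$, the average $\bar y_S$ is in $BV$ and
\[
Q\,\partial_j\bar y_S=\p_\sharp\big[\big(p_j\langle dx,\vec S\rangle+O(\theta^2)\big)\|S\|\big].
\]
Set $\mathcal Lv:=\partial_i(Ja^{ij}\partial_jv)-JF^j\partial_jv$. From \eqref{e:lap} and Lemma \ref{l:comp} we conclude
\begin{equation}\label{e:lin}
|\langle\mathcal L\bar y_S,\zeta\rangle|\le C\delta\,\|\zeta\|_{C^1}\qquad\text{for all }\zeta\in C^1_c(B_7).
\end{equation}

\emph{The linear correction.} By Lemma \ref{l:chain}, $Ja^{ij}-\delta^{ij}$ is small in $C^{3/2}$ and $F^j$ is small in $C^{1/2}$. The coefficients are continuous and $D\bar y_S$ is a finite measure. Hence a fine mollification $\tilde y$ of $\bar y_S$ satisfies \eqref{e:lin} in $B_6$, and $\|\tilde y-\bar y_S\|_{L^1(B_6)}\le\delta$. Let $\chi\in C_c^\infty(B_6)$ equal $1$ on $B_5$, and solve $\mathcal Le=\chi\,\mathcal L\tilde y$ in $B_6$ with zero boundary values.

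For a bounded $f$, the Dirichlet problem $\mathcal L^*\zeta=f$ has a solution with $\|\zeta\|_{C^1}\le C\|f\|_\infty$, by perturbation from the Laplacian. Thus
\[
\Big|\int e\cdot f\Big|=|\langle\mathcal L\tilde y,\chi\zeta\rangle|\le C\delta\|f\|_\infty,
\]
that is, $\|e\|_{L^1}\le C\delta$. The map $v=\tilde y-e$ solves $\mathcal Lv=0$ in $B_5$ and has $L^1$ norm at most $C\bar h$. Therefore
\[
\|v\|_{C^2(\bar B_4)}\le C\bar h,\qquad \|v-\bar y_S\|_{L^1(B_4)}\le C\delta .
\]

\emph{The nonlinear correction.} The metric induced on the graph of $v$ differs from $a$ by at most $C\bar h$ in $C^1$. So on this graph, by \eqref{e:G},
\[
\Delta y-F=J^{-1}\mathcal Lv+O(\bar h^2+\delta)=O(\delta).
\]
Its mean curvature vector is almost vertical, and hence is $O(\delta)$. In the original coordinates we have found a map $\tilde u$ on $B_{r/4}(x)$ with $|\bH(\tilde u)|\le C\eps\,\omega(h)$. Lemma \ref{l:pde}(b) gives a model $u'$ within $C\eps r^2\omega(h)$ of $\tilde u$. It satisfies \eqref{e:center} and $|u'-u|\le Ch$. Finally, \eqref{e:center2} follows from Lemma \ref{l:pde}(a) and the interpolation used in Lemma \ref{l:chain}, applied to $u'-u$. \qed

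\subsection{Proof of Theorem \ref{t:cm}}
Fix $x\in B_{3/2}$ and $j\ge1$, and set $r=r_j$, $h=\eps r^k$. Let $u,u'$ be centered models of generation $j-1$ or $j$ whose cutoff functions have $x$ in their support. Both are $Ch$-close on $B=B_{r/10}(x)$. Together with \eqref{e:center2} and \eqref{e:center} this gives
\[
\|u-u'\|_{0;B}\le C\eps r^k,\qquad \|u-u'\|_{\sigma;B}\le C\eps r,\qquad \fint_B|u-u'|\le C\eps r^2\omega(h).
\]
We interpolate between the first two bounds, using $k(1-s/\sigma)\ge s+1$, and apply Lemma \ref{l:pde}(c) to the third:
\begin{equation}\label{e:diff}
\|u-u'\|_{s;B}\le C\eps r^{s+1},\qquad \|u-u'\|_{1;B_{r/20}(x)}\le C\eps r^2\omega(h).
\end{equation}
Since $\psi_j-\psi_{j-1}=\sum_{i,i'}\chi_{j,i}\chi_{j-1,i'}(u_{j,i}-u_{j-1,i'})$, the $j$-th term of \eqref{e:phi} has $C^s$ norm at most $C\eps r_j$. This proves the convergence and (i).

Let $x\notin\Gamma$ and choose $j\ge1$ with $r_{j+1}<\ell(x)\le r_j$. Near $x$ we have $\varphi=(1-\beta_j)\psi_{j-1}+\beta_j\psi_j$. Thus $\varphi=\sum\chi_iu_i$ is a convex combination of boundedly many models as above, with $|D^l\chi_i|\le Cr^{-l}$. Claims (ii) and (iv) then follow from Proposition \ref{p:center}. The derivatives of $\sum\chi_i$ vanish, so \eqref{e:diff} gives at $x$
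\[
|\varphi-u_i|\le Ch,\qquad |D\varphi-Du_i|+\Big|D^2\varphi-\sum\chi_iD^2u_i\Big|\le C\eps\,\omega(h).
\]
The operator $\bH$ is affine in the second derivatives, and the $D^2u_i$ are bounded. By \eqref{e:coeff},
\[
\bH(\varphi)=\sum\chi_i\,\bH(u_i)+O(\eps\,\omega(h))=O(\eps\,\omega(h)),
\]
which is (iii).

If $x\in\Gamma$, the $j$-th partial sum of \eqref{e:phi} equals $\psi_j$ near $x$, and the same estimates apply to $\psi_j$. Letting $j\to\infty$ we get (ii) and (iii) at $x$. \qed

\subsection{Proof of Theorem \ref{t:approx}}
Cover $B_{5/4}\setminus\Gamma$ by balls $B_{\ell(x_i)/8}(x_i)$ whose doubles have bounded overlap. Take a partition of unity subordinate to the doubles, with $|D\chi_i|\le C/\ell(x_i)$. Flatten along $\varphi$ at scale $\ell(x_i)/16$ around $x_i$. By Theorem \ref{t:cm} and \eqref{e:G}, Assumption \ref{a:flat} holds with $\bar h^2=CE(x_i)$ and $\bar\eps=C\eps|\log\eps|$. Scaling back the maps of Proposition \ref{p:strong}, we obtain maps $N_i$ on $B_{\ell(x_i)/4}(x_i)$.

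Let $N$ be their interpolation, extended by $Q\cur0$ on $\Gamma$. Since $|N_i|\le C\bh$, we have $|DN|\le C\sum\chi_i|DN_i|+CE^{1/2}$. This gives \eqref{e:N1}. As $|N|\le C\bh$, it also shows that $N$ is Lipschitz across $\Gamma$. Outside a subset of $L_x$ of measure $CE^{1+\gamma}\ell^m$, all the relevant $N_i$ coincide with the slice of $T_\varphi$, and hence so does $N$. This gives the first estimate in \eqref{e:N2}. It implies
\[
\fint_{L_x}|\bm\eta\circ N-(\bar y_T-\varphi)|\le C\bh E,
\]
and the second estimate follows from Theorem \ref{t:cm}(iv). Over $\Gamma$ the current $T_\varphi$ is carried by $\pi_0$, so it equals its own projection. \qed

\section{Collapse of the sheets and splitting}

Both Proposition \ref{p:split} and Theorem \ref{t:dim} rely on the following improvement of the height.

\begin{proposition}\label{p:collapse}
Given $\eta,\alpha,\kappa\in(0,1)$ and $K\ge k$, there is $\eps_*>0$ with the following property. Let $\eps\le\eps_*$, and let $u,x,r,h,u'$ be as in Proposition \ref{p:center}. Set $\beta=m-2+\alpha$, and assume one of the following:
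\begin{itemize}
\item[(a)] $\cH^\beta_\infty\big(\{\Theta\ge Q\}\cap\bC_{r/8}(x)\big)\ge\kappa r^\beta$;
\item[(b)] $\int_{\p^{-1}(B)}|y-v|^2\,d\|T\|\le\eps_*h^2r^m$ for a ball $B\subset B_{r/8}(x)$ of radius $\kappa r$ and a Borel map $v$ on $B$.
\end{itemize}
Then $u'$ is $\eta h$-close on $B_{r/8}(x)$.
\end{proposition}

\begin{proof}
Consider a sequence of counterexamples with $\eps_*\to0$; we omit its index. Flatten as in Section \ref{ss:center}, so that $\bar\eps\to0$ and $\delta=o(\bar h)$. By Lemma \ref{l:blow} we may assume $f/\bar h\to w$. We first show that
\begin{equation}\label{e:collapsed}
w=Q\cur{\bm\eta\circ w}\qquad\text{in }B_3 .
\end{equation}
In case (b), the integral of $\mathcal G(f,Q\cur{\bm\eta\circ f})^2$ over a ball of fixed radius is $o(\bar h^2)$. So the equality holds on a ball, and (Q3) gives \eqref{e:collapsed}.

In case (a), discard the points $(x,y)\in\spt S\cap\bC_2$ for which $\be_S(B_t(x))>\Lambda\bar h^2t^\beta$ for some $t\in[\bar h,1]$. Since $|y|\le\bar h\le t$, Vitali's lemma and Lemma \ref{l:comp} show that they form a set of $\cH^\beta_\infty$ measure at most $C/\Lambda$. Fix $\Lambda$ large. The sets of the remaining points with $\Theta\ge Q$ then subconverge, in the Hausdorff distance, to a compact subset of $\bar B_2\times\{0\}$ with positive $\cH^\beta_\infty$ measure. By (Q3) it suffices to show that $w$ has multiplicity $Q$ at each point $x_\infty$ of this set.

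Take remaining points $z_0=(x_0,y_0)$ with $x_0\to x_\infty$ and, along a subsequence, $y_0/\bar h\to y_\infty$. Define $\phi\in BV$ by $\int\phi\,\zeta\,dx=S(|y-y_0|\,\zeta\,dx)$, and let $\phi_t$ be its mean on $B_t(x_0)$. Fix $\mu\in(0,1)$. For $t\in[\mu\bar h,1]$ we have
\begin{equation}\label{e:smallex}
t^{-m}\be_S(B_t(x_0))\le\Lambda\mu^{-m}\bar h^\alpha\to0 .
\end{equation}
Since $\partial S=0$, we have $|D\phi|\le C\p_\sharp(\theta\|S\|)$. The Poincar\'e and Cauchy--Schwarz inequalities give
\[
|\phi_t-\phi_{t'}|\le Ct\,\big(t^{-m}\be_S(B_t(x_0))\big)^{1/2}\qquad\text{for }t/2\le t'\le t .
\]
The right hand side is at most $C\sqrt\Lambda\,\bar h\,t^{\alpha/2}$ for $t\ge\bar h$, and it is $o(\bar h)$ for $\mu\bar h\le t\le\bar h$.

By \eqref{e:smallex} the mass of $S$ in $\bC_{\mu\bar h}(x_0)$ is $(Q+o(1))|B_{\mu\bar h}|$. By monotonicity at least $(Q-o(1))|B_{\mu\bar h}|$ of it lies in $\bB_{\mu\bar h}(z_0)$. Hence $|\phi_{\mu\bar h}|\le C\mu\bar h+o(\bar h)$. We sum over dyadic radii, divide by $\bar h$, pass to the limit and let $\mu\to0$. The result is
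\[
\fint_{B_t(x_\infty)}\sum_i|w_i-y_\infty|\le C(\Lambda,\alpha)\,t^{\alpha/2}\qquad\text{for }0<t<1 .
\]
By continuity $w(x_\infty)=Q\cur{y_\infty}$, and \eqref{e:collapsed} is proved.

By Proposition \ref{p:strong}, $\|\bm\eta\circ f-\bar y_S\|_{L^1(B_4)}=o(\bar h)$. Let $S'$ be obtained by flattening along $u'$ instead of $u$, at the same scale. Its height is at most $C\bar h$, and by \eqref{e:collapsed} and \eqref{e:center}
\[
\int_{\bC_3}|y|^2\,d\|S'\|=o(\bar h^2).
\]
By \eqref{e:lap} and \eqref{e:F}, in the weak sense on $S'$,
\[
\Delta|y|^2=2|\nabla^{S'}y|^2+2y\cdot F\ge-C\bar\eps\,\bar h^2 .
\]
We apply the mean value inequality for subsolutions on stationary varifolds \cite[Sections 17--18]{Sim}. Its proof uses the same radial field as the monotonicity formula, and so it holds for $C^1$ metrics. We obtain
\[
\sup_{\spt S'\cap\bC_2}|y|^2\le C\int_{\bC_3}|y|^2\,d\|S'\|+C\bar\eps\,\bar h^2=o(\bar h^2),
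\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:split}]
If $\ell_0(x')=r_j$, there is a chain at $x'$ ending with radius $r=16r_j$. Apply Proposition \ref{p:collapse} with $h=A\eps r^k$, $K=k$, $\eta=16^{-k}$ and $\kappa=1/32$. Its conclusion would contradict the definition of $\ell_0(x')$. So (b) fails, and this is (i).

In (ii) the bound $\ell(x)\le|x|/2$ follows from the triangle inequality. Each $x\in B_r\setminus\Gamma$ lies in a ball $B_{\ell_0(x')}(x')$ with $\ell(x)\le2\ell_0(x')$. From $2\ell_0(x')\le|x'|\le r+\ell_0(x')$ we get $\ell_0(x')\le r$. Hence $B_{2\ell_0(x')}(x')\cap B_r$ contains a ball of radius $\ell_0(x')/2$. By Vitali's lemma, select disjoint balls $B_{2\ell_0(x_i')}(x_i')$ such that every ball $B_{2\ell_0(x')}(x')$ of the family meets a selected one of at least half its radius. Then
\[
\int_{B_r}\bh^2\le C\eps^2\sum_i\ell_0(x_i')^{m+2k},
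\]
and we conclude by (i).
\end{proof}

\section{Proof of the unique continuation theorem}

\subsection{Reduction}
Take $s=2$, $\sigma=5/2$, and $k,\eps$ as in Assumption \ref{a:par}. Dilate $T$ by $1/t$, with $t$ small. Then Assumption \ref{a:main} holds, and $\spt T\cap\bC_r\subset\bB_{2r}$ for $r\le4$. If $r_j>|x|/2$, then $B_{r_j}(x)\subset B_{3r_j}$. The hypothesis, used at the radius $6tr_j$, gives a model on $B_{r_j}(x)$ which is $t^{-1}(6tr_j)^k$-close. For small $t$ it follows that $\ell_0(x)\le|x|/2$.

Taking the given models for $v$ in \eqref{e:split}, we see that $\int_{B_r}\bh^2$ vanishes to infinite order as $r\to0$. So does $\ell(x)$ as $x\to0$, because it is Lipschitz. Moreover $\varphi(0)=0$ and $D\varphi(0)=0$.

From now on $S=T_\varphi$, $G$ is the corresponding $C^1$ metric, and $\theta,p,F,\Omega$ are as in Section \ref{s:flat}. Note that $G(0)=\Id$. Set
\[
H:=|\vec H|,\qquad \cE:=\theta^3+|y|^3 .
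\]
Integrals over balls of $\R^m$ are taken with respect to $dx$, and all the others with respect to $\|S\|_G$.

By Theorem \ref{t:cm} and \eqref{e:coeff}, $H\le C\omega(\bh)$ on $\spt S$. By Theorem \ref{t:approx}, the integrals of $1$, $\theta^2$ and $\cE$ over $\p^{-1}(L_x)$ are at most $C\ell^m$, $CE\ell^m$ and $CE^{1+\gamma}\ell^m$. Since $k\ge1+2/\gamma$, we have $E^{1+\gamma}\le\ell\,\bh^2$. Over $\Gamma$, both $\cE$ and $H$ vanish a.e.

Cover $B_r\setminus\Gamma$ by Whitney balls $L_x$, $x\in B_r$, such that the balls $B_{\ell(x)/10}(x)$ are disjoint. A fixed fraction of each of the latter lies in $B_r$, because $\ell(x)\le r$. Together with \eqref{e:split} we get, for all $r\le1$,
\begin{equation}\label{e:balls}
\int_{\bC_r}\cE\le C\int_{B_r}\ell\,\bh^2,\qquad \int_{\bC_r}H^2\le C\int_{B_r}\omega(\bh)^2,\qquad \int_{B_r}\bh^2\le C\int_{\bC_r}|y|^2 .
\end{equation}
Integrating in $r$, the same inequalities hold with any weight which is a nonnegative nonincreasing function of $|x|$. The covering also shows that $\int_{\bC_r}(\theta^2+|y|^2)$ vanishes to infinite order.

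\subsection{Three variations}
Let $a_{ij}(x)=G_{ij}(x,0)$, and let $\nu_{\alpha\beta}(x)$ be the inverse of the matrix $G(\nabla y^\alpha,\nabla y^\beta)$ at $(x,0)$. Both are $C^1$. Until the end of this section we use the products
\[
y\cdot y'=\nu_{\alpha\beta}\,y^\alpha y'^\beta,\qquad p:p'=a^{ij}\,p_i\cdot p'_j
\]
and the associated norms. For functions of $x$, $\nabla$ is the gradient for $a$, while $\dv$ is the Euclidean divergence.

\begin{lemma}\label{l:var}
For $X\in C^1_c(B_1,\R^m)$ and $b\in C^1_c(B_1)$,
\begin{align}
\Big|\int\tfrac12|p|^2\dv X-p:(p\,DX)\Big|&\le C\int|X|\,\theta(\theta+H)+|DX|\,\cE,\label{e:I}\\
\Big|\int b|p|^2+y\cdot p\nabla b\Big|&\le C\int|b||y|(\theta+H)+(|b|+|Db|)\,\cE,\label{e:O}\\
\Big|\int|y|^2\dv X+2y\cdot pX\Big|&\le C\int|X||y|^2+(|X|+|DX|)\,\cE.\label{e:L}
\end{align}
\end{lemma}

\begin{proof}
We regard $X$ as a horizontal field independent of $y$. Each inequality comes from expanding a function whose integral vanishes. Where $\theta>1/2$ that function is bounded by the integrand on the right, so we assume $\theta\le1/2$.

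For \eqref{e:O} use the field $b\,\nu_{\alpha\beta}y^\beta\nabla y^\alpha$ in the first variation. The metric of the tangent plane in the coordinates $x$ is $a+O(\theta+|y|)$. The terms containing $D\nu$ or $F$ are $O(|b||y|(\theta+H))$, by \eqref{e:F}.

For \eqref{e:L} use the field $|y|^2X$. We have $\dv_SX=\dv X+O(|X|+\theta|DX|)$. Moreover, $dy$ maps the tangential part of $X$ to $pX+O(\theta^2|X|)$.

For \eqref{e:I} we use both stationarity and $\partial S=0$:
\begin{equation}\label{e:null}
\int\Big(\dv_SX-\frac{\langle d(\iota_X\Omega),\xi\rangle}{|\xi|_G}\Big)=0,\qquad \xi=\vec S .
\end{equation}
At a given point the integrand is linear in $(X,DX)$, so we can treat two cases.

Suppose first that $X$ is constant. By Cartan's formula the integrand, multiplied by $|\xi|_G$, equals
\[
\partial_X\big(|\xi|_G-\Omega(\xi)\big)+d\Omega(X\wedge\xi),
\]
where $\xi$ is kept fixed. For every value of $G$, the function $|\xi|_G-\Omega(\xi)$ vanishes to second order at $\xi=\vec\pi_0$. So the first term is $O(|X|\theta^2)$. The vector $(X,pX)$ is tangent, and hence
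\[
X\wedge\xi=-(0,pX)\wedge\xi=-(0,pX)\wedge\vec\pi_0+O(|X|\theta^2).
\]
By \eqref{e:dOmega} the second term is $O(|X|\theta(H+\theta))$.

Suppose next that $X$ vanishes at the point. Then no derivative of $G$ appears, and we can freeze $G$. In suitable linear coordinates $(\tilde x,y)$, with $\tilde x=x+My$, the metric is a product and $\Omega$ is the volume form of the first factor. The two factors are $a$ and $\nu$, up to $O(|y|)$. The tangent plane has slope $\tilde p=p+O(\theta^2)$, and along it $X$ has differential $\tilde D=DX(\Id-M\tilde p)$ with respect to $\tilde x$. The integrand of \eqref{e:null} is therefore
\[
\tr\big((\Id+\tilde p^*\tilde p)^{-1}\tilde D\big)-\frac{\tr\tilde D}{\sqrt{\det(\Id+\tilde p^*\tilde p)}}=\tfrac12|p|^2\dv X-p:(p\,DX)+O(|DX|\,\cE).\qedhere
\]
\end{proof}

\subsection{The Carleman estimate}
Let $\rho=|x|$, and let a prime denote $\rho\,\partial_\rho$. Set
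\[
\mu:=a^{ij}\partial_i\rho\,\partial_j\rho,\qquad Y:=\mu^{-1}\rho\nabla\rho,\qquad Z:=pY .
\]
Since $a$ is $C^1$ and $a(0)=\Id$, we have $\mu=1+O(\rho)$, $|D\mu|\le C$ and $DY=\Id+O(\rho)$. For a radial function $b$ we have exactly $Y(b)=b'$ and $\nabla b=\rho^{-2}\mu\,b'\,Y$. For $\tau\ge m$ define
\begin{gather*}
\Phi:=\tau(\log\rho-\rho^{1/2}),\qquad \varpi:=\rho^{-m}e^{-2\Phi},\\
\lambda:=\Phi'+\tfrac{m-2}2,\qquad f:=\lambda\Phi'+\tfrac12\Phi'',\qquad V:=Z-\Phi'y .
\end{gather*}
On $B_1$ we have $\tau/2\le\Phi'\le\tau$, $\Phi''=-\frac\tau4\rho^{1/2}$, $\Phi'''<0$ and $(\rho^2\varpi)'=-2\lambda\rho^2\varpi$. The weights $\rho^i\varpi$ are decreasing for $i\le3$.

Fix $R\le1/4$. We apply \eqref{e:I} with $X=\rho^2\varpi Y$, \eqref{e:O} with $b=\Phi'\rho^2\varpi$, and \eqref{e:L} with $X=f\varpi\mu Y$. In each case we multiply by a cutoff which equals $1$ on $B_R$ and is supported in $B_{2R}$. The singularity at $\rho=0$ is harmless, because of the vanishing to infinite order. The region $\rho\ge R$ contributes at most $C_R\tau^3\varpi(R)$. Set
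\[
\mathcal R:=\int_{\bC_R}\varpi\big(\tau^2\rho|y|^2+\rho^3H^2+\tau^3\cE\big)+C_R\tau^3\varpi(R).
\]
By Young's inequality, each of the three integrals
\begin{gather*}
\int_{\bC_R}\varpi\big(2\lambda\mu|Z|^2-\Phi'\rho^2|p|^2\big),\qquad
\int_{\bC_R}\varpi\big(\Phi'\rho^2|p|^2+(\Phi''-2\lambda\Phi')\,\mu\,y\cdot Z\big),\\
\int_{\bC_R}\varpi\mu\big(f'|y|^2+2f\,y\cdot V\big)
\end{gather*}
has absolute value at most $C\mathcal R+C\int_{\bC_R}\varpi\rho^3\theta^2$. Here and below $C$ is independent of $\tau$ and $R$.

Next use \eqref{e:O} with $b=\rho^3\varpi$, together with $\theta^2\le C(|p|^2+\cE)$. We get
\[
\int_{\bC_R}\varpi\rho^3\theta^2\le C\tau\int_{\bC_R}\varpi\rho^2|y|\theta+C\mathcal R,\qquad\text{and hence}\qquad \int_{\bC_R}\varpi\rho^3\theta^2\le C\mathcal R .
\]
Add the first two of the three integrals and subtract the third. The integrand becomes
\[
\varpi\mu\Big(2\lambda|V|^2-\big(\lambda\Phi''+\tfrac12\Phi'''\big)|y|^2\Big).
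\]
Therefore
\begin{equation}\label{e:carleman}
\tau^2\int_{\bC_R}\varpi\rho^{1/2}|y|^2\le C\mathcal R .
\end{equation}

\subsection{Absorbing the errors}
We have $\dv(\varpi x)=-2\Phi'\varpi\le-\tau\varpi$ and $|D(\ell\,\bh^2)|\le C\bh^2$. We use \eqref{e:balls} and integrate by parts; the boundary term has the favourable sign. Thus
\[
\tau^3\int_{\bC_R}\varpi\,\cE\le C\tau^3\int_{B_R}\varpi\,\ell\,\bh^2\le C\tau^2\int_{B_R}\varpi\rho\,\bh^2 .
\]
Distinguishing whether or not $\bh\ge\rho^{2\tau}$, we find $\omega(\bh)\le C\tau|\log\rho|\,(\bh+\rho^{2\tau})$. Since $\varpi\rho^{4\tau}\le C$ on $B_R$, \eqref{e:balls} gives
\[
\int_{\bC_R}\varpi\rho^3H^2\le C\tau^2\int_{B_R}\varpi\rho\,\bh^2+C\tau^2 .
\]
By the last inequality in \eqref{e:balls}, and since $\varpi(R)\ge1$, \eqref{e:carleman} becomes
\[
\int_{\bC_R}\varpi\rho^{1/2}|y|^2\le C\int_{\bC_R}\varpi\rho\,|y|^2+C_R\,\tau\,\varpi(R).
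\]
Choose $R$ with $CR^{1/2}\le1/2$. Then
\[
\int_{\bC_{R/2}}\rho^{1/2}|y|^2\le C_R\,\tau\,\frac{\varpi(R)}{\varpi(R/2)}\longrightarrow0\qquad\text{as }\tau\to\infty .
\]
So $S$ is carried by $\pi_0$ in $\bC_{R/2}$, and $T=Q\cur{\cM}$ there. This proves Theorem \ref{t:uc}. \qed

\section{The dimension bound}

\begin{proof}[Proof of Theorem \ref{t:dim}]
Suppose that the theorem fails, and work in a chart. Since $\Theta$ is an integer outside a set of dimension $m-2$, there are $Q\in\mathbb N$ and $\beta\in(m-2,m-1)$ such that the set $\mathcal S$ of singular points of density $Q$ has dimension larger than $\beta$. Take the point of $\mathcal S$ given by Lemma \ref{l:count}. After an affine change of coordinates it is the origin, and $g(0)=\Id$. Shifting the indices, we find $\kappa,\delta\in(0,1)$ such that
\[
\mathcal J:=\big\{j:\ \cH^\beta_\infty(\mathcal S\cap\bB_{r_j/8})\ge\kappa r_j^\beta\big\}
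\]
has lower density larger than $\delta$.

The function $j\mapsto\#(\mathcal J\cap[0,j))-\delta j$ tends to infinity. Taking its minimum points on half lines, as in the rising sun lemma, we find arbitrarily large $j_0$ such that
\begin{equation}\label{e:sun}
n_i:=\#\big(\mathcal J\cap[j_0,j_0+i)\big)\ge\delta i\qquad\text{for all }i\ge0 .
\end{equation}
In particular $j_0\in\mathcal J$. Along a subsequence of these indices, the blow-ups of $T$ at scale $r_{j_0}$ converge to an area minimizing cone. By the upper semicontinuity of $\Theta$ and of $\cH^\beta_\infty$, the points where this cone has density $Q$ form a set of positive $\cH^\beta$ measure. The cone is invariant under translations along this set, hence along at least $m-1$ directions, and so it is a plane. After a rotation it is $Q\cur{\pi_0}$.

Fix $s=2$, $\sigma=5/2$ and any large $k$. Set $K=k/\delta$ and $\eta=16^{-K}$, and take any $\eps$ below the corresponding $\eps_*$ of Proposition \ref{p:collapse}. For a large $j_0$ in our subsequence, the blow-up at scale $r_{j_0}$ satisfies Assumption \ref{a:main}. By \eqref{e:sun}, the numbers $h_i:=A\eps\,\eta^{n_i}$ satisfy
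\[
\eps r_i^K\le h_i\le A\eps r_i^k .
\]
We construct by induction an infinite chain at $0$ in which $u_i$ is $h_i$-close. The model $u_0$ exists by the choice of $A$. If $j_0+i\notin\mathcal J$, we let $u_{i+1}$ be the restriction of $u_i$. If $j_0+i\in\mathcal J$, we obtain $u_{i+1}$ from Proposition \ref{p:collapse}(a).

By Lemma \ref{l:chain}, $|y|\le C\eps|x|$ on $\spt T$ near $0$. Since $\eps$ is arbitrarily small, every tangent cone at $0$ is supported in $\pi_0$; it equals $Q\cur{\pi_0}$ because the projection has multiplicity $Q$. Scaling back, for all small $r$ there is a model on $B_r$ within $C(k,j_0)\,r^k$ of $\spt T\cap\bB_r$. Since $k$ is arbitrary, Theorem \ref{t:uc} shows that $0$ is regular. This contradicts $0\in\mathcal S$.
\end{proof}

\appendix

\section{Three estimates for minimal graphs}

\begin{lemma}\label{l:pde}
There is a geometric $c_0>0$ such that the following holds for $B=B_r(x)$, $r\le1$, and $\eps$ small. Here $B'$ is a smaller concentric ball, and the constants depend also on the ratio of the radii.
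\begin{itemize}
\item[(a)] A model $u$ on $B$ satisfies $\|u-u(x)\|_{t;B'}\le C(\operatorname{osc}_Bu+\eps r)$ for $t=5/2$ and $t=\sigma$.
\item[(b)] For every $C_1$ there are $c,C>0$ as follows. Let $\tilde u\in C^2(\bar B)$ and $0<h\le r$ satisfy
\[
|D\tilde u|+r|D^2\tilde u|\le c,\qquad |\bH(\tilde u)|\le C_1\eps\,\omega(h),\qquad \eps r^2\omega(h)\le ch .
\]
Then there is a model $u$ on $B$ with $\|u-\tilde u\|_{1;B}\le C\eps r^2\omega(h)$.
\item[(c)] If $u,u'$ are models on $B$ with $|D^2u|\le1$ and $|u-u'|\le h$, then
\[
\|u-u'\|_{1;B'}\le C\fint_B|u-u'|+C\eps r^2\omega(h).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The principal part of \eqref{e:H} is diagonal and within $C(c_0+\eps)$ of the Laplacian. We fix $c_0$ so small that the $W^{2,2m}$ estimates of the Laplacian hold for it, and use the standard linear theory \cite{GT}.

For (a), rescale to the unit ball. Since $|\mathbf b|\le C\eps$, we first get the bound in $W^{2,2m}\subset C^{3/2}$. We then iterate the Schauder estimates, using $\|Dg\|_{C^{t-2}}\le C\eps$.

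For (c), by \eqref{e:coeff} the difference $v=u'-u$ satisfies $|a^{ij}(x,u',Du')\partial_{ij}v|\le C(|Dv|+\eps\,\omega(h))$. The claim is the interior $W^{2,2m}$ estimate.

For (b), rescale to the unit ball and set $\delta=\eps r\,\omega(h)$. If $|w|\le h/r$ and $|Dw|\le c_0$, then
\[
|\bH(\tilde u+w)-\Delta w|\le C\delta+C(c+\eps+|Dw|)\big(|D^2w|+|Dw|+|w|\big),
\]
where only the first constant depends on $C_1$. So, for $C_2$ large and $c$ small, the map $w\mapsto\Delta^{-1}(\Delta w-\bH(\tilde u+w))$ preserves the closed ball of radius $C_2\delta$ in $W^{2,2m}\cap W^{1,2m}_0$. It is weakly continuous there, because this space embeds compactly in $C^1$ and $\bH$ is affine in the second derivatives. The Schauder--Tychonoff theorem gives a fixed point $w$. By interior regularity $u=\tilde u+w$ is $C^2$, and it is the required model.
\end{proof}

\section{Harmonic coordinates}

The next lemma is well known in substance; compare \cite{AKKLT}.

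\begin{lemma}\label{l:harmonic}
A $C^{1,1}$ submanifold $\Sigma$ of Euclidean space has local $C^{1,1}$ parametrizations $\iota$ in which $Dg$ is log-Lipschitz. If $\Sigma$ is $C^2$, so is $\iota$. If $\Sigma$ is $C^{l,\alpha}$, with $l\ge2$ and $0<\alpha<1$, so are $\iota$ and $g$.
\end{lemma}

\begin{proof}
Write $\Sigma$ locally as a graph, extend it to an entire one and mollify. The resulting manifolds have uniformly bounded second fundamental form $\mathrm{II}$. Hence their curvature is bounded, by the Gauss equation, and their injectivity radius is bounded below. By \cite{JK} they have harmonic coordinates on balls of a fixed size, with uniform $C^{1,1/2}$ bounds for $g$ and $g^{-1}$. In these coordinates
\[
g^{ab}\partial_{ab}g_{ij}=-2\,\mathrm{Ric}_{ij}+\mathcal Q_{ij}(g,Dg),\qquad \partial_{ij}\iota=\Gamma_{ij}^a\partial_a\iota+\mathrm{II}(\partial_i\iota,\partial_j\iota),
\]
where $\mathcal Q$ is quadratic in $Dg$. The right hand sides are bounded. So $\iota$ is bounded in $C^{1,1}$, and $g$ is locally bounded in $W^{2,q}$, for a fixed $q>\dim\Sigma$.

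Since $g$ is Lipschitz, the $L^q$ means of $g^{ab}(z_0)\partial_{ab}g$ on all small balls centered at $z_0$ are uniformly bounded. Split the Newtonian potential of this function into dyadic annuli around $z_0$. The ball of radius $2|z-z_0|$, and each of the larger annuli, contributes at most $C|z-z_0|$ to $Dg(z)-Dg(z_0)$. Hence $|Dg(z)-Dg(z_0)|\le C\omega(|z-z_0|)$.

These bounds pass to the limit. If $\Sigma$ is $C^2$, then $\mathrm{II}$ converges locally uniformly, and both equations persist, with $\mathrm{Ric}$ given by the Gauss equation. The remaining claims follow from them by the Schauder estimates and induction on $l$.
\end{proof}

\section{Counting scales}

\begin{lemma}\label{l:count}
Let $\mathcal S\subset\R^d$ have Hausdorff dimension larger than $\beta>0$. Let $L_j(z)$ be the half open $16$-adic cube of side $r_j$ which contains $z$. Then there are $z\in\mathcal S$ and $c>0$ such that the set $\{j:\cH^\beta_\infty(\mathcal S\cap L_j(z))\ge cr_j^\beta\}$ has positive lower density.
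\end{lemma}

\begin{proof}
We may assume $\mathcal S\subset L_0=[0,1)^d$. Denote the side of a cube $L$ by $r(L)$. The \emph{content} of a set is the infimum of $\sum r(L_i)^\beta$ over its covers by $16$-adic cubes; it is comparable to $\cH^\beta_\infty$. Let $\mathfrak c(L)$ be the content of $\mathcal S\cap L$. Then
\[
\mathfrak c(L)=\min\Big\{r(L)^\beta,\ \sum_{L'\text{ son of }L}\mathfrak c(L')\Big\}.
\]
Call $L$ \emph{thick} if $\mathfrak c(L)\ge\frac12r(L)^\beta$.

Let $\mathcal S'$ be the set of points of $\mathcal S\cap L$ which lie in no thick subcube of $L$. If subcubes $L_i$ cover $\mathcal S'$ and meet it, then the content of $\mathcal S'$ is at most $\sum\mathfrak c(L_i)\le\frac12\sum r(L_i)^\beta$. Taking the infimum, we see that this content is zero. So $\cH^\beta$-almost every point of $\mathcal S$ lies in infinitely many thick cubes.

Set $\nu(L_0)=\mathfrak c(L_0)$, and inductively divide $\nu(L)$ among the sons of $L$ in proportion to $\mathfrak c$. The sum of $\nu$ over any disjoint family of cubes is at most $1$. In passing from $L$ to a son with $\mathfrak c>0$, the ratio $\nu/\mathfrak c$ does not change if $L$ is not thick. Otherwise it is multiplied by at least $16^{-d}$. Hence a thick cube of side $r_j$ with at most $\delta j$ thick ancestors has $\nu(L)\ge\frac12r_j^{\beta+d\delta}$. It follows that the points which lie in infinitely many such cubes form a set of dimension at most $\beta+d\delta$.

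Choose $\delta>0$ with $\beta+d\delta<\dim\mathcal S$. Then some $z\in\mathcal S$ lies in infinitely many thick cubes $L_j(z)$, and all but finitely many of them have more than $\delta j$ thick ancestors. For a large $i$, let $j$ be the first thick index with $j\ge i$. The number of thick indices below $i$ is then larger than $\delta j\ge\delta i$.
\end{proof}

\end{document}
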